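\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\sN}{{\mathsf N}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bv}{{\mathbf v}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{ThA}{Theorem A}
\newtheorem*{ThB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Paragraph}[Theorem]{}

\title[Polystable local uniformization]{Singularities in positive and mixed characteristic, elimination of the defect and polystable local uniformization}
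\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove local uniformization over an algebraically closed valued field of residue characteristic $p$, in every dimension and for every $p$, mixed characteristic included. In particular, a quasi-compact smooth rigid space over such a field is covered by finitely many affinoid open sets with polystable reduction.
\end{abstract}

\maketitle
\tableofcontents

\part*{Introduction}

Resolution of singularities and semistable reduction have a common local form. Given a valuation, one asks for a model whose singularities at the center of the valuation are described by monomials. Over fields of characteristic zero this was achieved by Zariski \cite{Z}, long before the global theorem of Hironaka \cite{H64}.

In residue characteristic $p>0$, resolution is known up to dimension three, by work of Abhyankar, Lipman, and Cossart and Piltant (\cite{Ab}, \cite{Li}, \cite{CP}). In higher dimension, Bravo and Villamayor \cite{BV} showed how to eliminate variables without hypersurfaces of maximal contact. This leads to a simplification of the singularities, but the resulting monomial case remains to be resolved. Along a valuation, the known obstruction is the {\em defect} of extensions of degree $p$.

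\medskip

{\bf The aim of this paper.} We remove this obstruction. Throughout, $K$ is an algebraically closed field with a real non-archimedean absolute value and residue characteristic $p>0$. Its valuation ring is $K^\circ$, and its characteristic is $0$ or $p$.

\begin{ThA}
Assume that $K$ is complete and non-trivially valued. Every quasi-compact smooth rigid space over $K$ has a finite covering by affinoid open sets, each of which has a formal model that is \'etale over
$$\Spf K^\circ\langle x_1,x_1',\dots,x_a,x_a',y_1,\dots,y_b\rangle/(x_ix_i'-\pi_i),\qquad 0\neq\pi_i\in K^\circ .$$
\end{ThA}

\begin{ThB}
Let $F/K$ be a finitely generated field extension, and let $R$ be a valuation ring of $F$ with $R\cap K=K^\circ$. If $K$ is non-trivially valued, assume that $R\otimes_{K^\circ}K=F$. Let $\Sigma\subset R\setminus\{0\}$ be finite. Then there are a transcendence basis $x$ of $F/K$ and a subring $A\subset R$ with fraction field $F$ such that:
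\begin{enumerate}
\item[(i)] $A$ is \'etale over a $K^\circ$-algebra generated by finitely many Laurent monomials $\lambda x^\alpha$;
\item[(ii)] $A$ contains $\Sigma$, and each element of $\Sigma$ is a monomial times a unit of $A$.
\end{enumerate}
If $K$ is trivially valued, the algebra in {\rm (i)} can be taken to be $K[x]$.
\end{ThB}

Theorem A is the local uniformization conjecture for non-archimedean spaces (see \cite{T3}), which is the local form of polystable reduction. It applies, for instance, over ${\mathbb C}_p$. The last assertion of Theorem B is Zariski's local uniformization over algebraically closed fields. Both theorems follow from Main Theorem \ref{main}, according to which every real valued function field over $K$ is an {\em unramified} extension of a rational function field.

\medskip

{\bf Other approaches.} Statements of this kind are known after a finite extension of the function field, by de Jong's alterations \cite{dJ}, and along valuations by Knaf and Kuhlmann \cite{KK2}. Temkin proved that over a trivially valued field a purely inseparable extension suffices \cite{T2}, and that Theorem A holds if open coverings are replaced by quasi-\'etale ones (\cite{T3}, see also \cite{Ha}). No extension is needed for Abhyankar valuations \cite{KK1}, nor in transcendence degree one (\cite{Ku2}, \cite{T1}).

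Perry and Schreieder have recently sketched a proof of resolution over perfect fields whose characteristic is large compared with the dimension \cite{PS}. The preprint \cite{Ti} announces resolution over all perfect fields; we have not verified it. We use neither of these works.

\medskip

{\bf Flows: a strategy for overcoming the defect.} As in \cite{KK2} and \cite{T2}, we argue by induction on the transcendence defect. However, we do not fix a projection. We look instead for a one parameter family of local automorphisms, a {\em flow}, that moves the valuation to a simpler one. It is found in three stages.
\begin{enumerate}
\item[1.] The geometric points that induce the given valuation form a homogeneous set. It contains {\em blocks}: affinoids whose reduction is a form of affine space over an imperfect field. A suitable rational line in such a reduction produces a flow.
\item[2.] If there is no such line, the block is rigid. A contraction argument based on Frobenius then shows that it can be moved in algebraic families.
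\item[3.] We move a rigid block of maximal dimension over a polydisc of increasing radius. At the boundary of the polydisc we find that the valuation was Abhyankar.
\end{enumerate}

Several ingredients have antecedents. Ultrapowers were applied to desingularization in \cite{Po}, and the polydisc of Section \ref{secpol} is a geometric version of Temkin's K\"ahler seminorm \cite{T4}. Rigidity rests on Tits' theory of wound unipotent groups \cite[Appendix B]{CGP}. Lemma \ref{additive} is a relative of the optimal approximation theorem of \cite{DK}. Proposition \ref{gap} uses the structure of algebras stable under differential operators \cite{H70}, which also underlies the $\tau$-invariant in \cite{BV}. Section \ref{secgen} adapts the usual generation argument for algebraic groups to generic points of valuations, in the spirit of \cite{HL}.

Part 1 reduces the problem to the construction of a flow. Blocks are studied in Part 2, and their rigidity in Part 3. The Main Theorem is proved in Part 4, and Theorems A and B are deduced in Part 5.

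\part{Charts and flows}

\section{Charts}

\begin{Paragraph}\label{conv}{\bf Conventions.}
A {\em valued field} $L$ carries a real non-archimedean absolute value; that of $K$ may be trivial. We write $L^\circ$, $\kappa_L$, $\gr L$ and $L^h$ for its valuation ring, residue field, graded residue field and henselization.

A {\em function field} $F$ is a finitely generated valued extension of $K$. A {\em graded basis} of $F$ is a tuple whose leading forms are a transcendence basis of $\gr F$ over $\gr K$. The {\em transcendence defect} $D(F)$ is the transcendence degree of $F/K$ minus the length of a graded basis, and $F$ is {\em Abhyankar} if $D(F)=0$.

A {\em Gauss extension} of $L$ is a finite unramified extension of a field $L(c_1,\dots,c_m)$ that has a Gauss norm with radii in $|L^\times|$. Its valuation ring is a local ring of a smooth $L^\circ$-scheme. Suppose that $L$ is algebraically closed or spherically complete. Then, by the stability theorem \cite{Ku1}, a finitely generated Abhyankar extension of $L$ with the same value group and separable residue extension is a Gauss extension.

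We call $F$ {\em non-degenerate} if every $K$-derivation $\partial$ satisfies a bound $|\partial f|\le C|f|$. This property is invariant under finite separable extensions. It implies that the completion of $F$ is separable over $F$, so that $F^h$ is algebraically closed in it. Hence:
\begin{equation}\label{dense}
\parbox{0.85\textwidth}{if $F_1$ is non-degenerate, and $F_1\to F^h$ is an algebraic isometric embedding with dense image, then $F_1^h\simeq F^h$.}
\end{equation}
A non-degenerate function field of transcendence degree $n$ with a discrete valuation is Abhyankar. Indeed, its completion has $p$-degree $n$, so its residue field has $p$-degree $n-1$.

Finally, $M$ is a very large algebraically closed, spherically complete extension of $K$ with value group ${\mathbb R}_{>0}$. All other fields are embedded in $M$. Let $\Gamma\subset\Aut(M/K)$ be the group of isometric automorphisms that act trivially on $\gr M$. By Kaplansky's uniqueness theorem \cite{Ka}, isometric $K$-embeddings of these subfields extend to automorphisms of $M$, and those that preserve leading forms extend to elements of $\Gamma$.
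\end{Paragraph}

\begin{Definition}
A function field $F$ is {\em inertial} if it is unramified over $K(x)$, for a transcendence basis $x$ that contains a graded basis.

A {\em chart} of $F$ consists of a tuple $t$, whose absolute values are a basis of $(|F^\times|/|K^\times|)\otimes{\mathbb Q}$, and a smooth $K(t)^\circ$-subalgebra $A\subset F^\circ$ with fraction field $F$. It is {\em adapted} to a function if the function lies in $K(t)^\times A^\times$. It is adapted to a form of top degree if, up to a factor in $K(t)^\times$, the form is the product of $\dlog t$ and a generator of the relative top forms of $A$. We say that $F$ is {\em uniformizable} if it has a chart adapted to any given finite set of non-zero functions and top forms.
\end{Definition}

\begin{Paragraph}\label{facts}{\bf First properties.}
Uniformizability passes to unramified extensions, because their valuation rings are localizations of \'etale algebras. Abhyankar function fields are uniformizable, since by the stability theorem they are unramified over the field generated by a suitable graded basis (cf. \cite{KK1}).

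Suppose that a chart is adapted to a graded basis. The residue field of $K(t)$ is the perfect field $\kappa_K$. So at the center of the valuation there are \'etale coordinates $(x',y)$ over $K(t)^\circ$, where $x'$ lifts a separating transcendence basis of the residue field of the center, and $y$ vanishes at the center. We call $x=(t,x',y)$ {\em coordinates} of the chart. They show that $F$ is inertial.
\end{Paragraph}

\begin{Lemma}\label{hens}
If $F^h\simeq F_1^h$ over $K$ and $F_1$ is inertial, then so is $F$.
\end{Lemma}

\begin{proof}
Take $x$ in $F^h$, containing a graded basis, with $F'=F(x)$ unramified over $K(x)$. Write $F'=K(x)(e)$, where $e$ is a residually simple root of a monic polynomial over $K(x)^\circ$. Let $\xi$ be the $M$-point of a smooth model of $F'$ given by $F'\subset M$. By Hensel's lemma, $x$ is injective on a neighborhood $U$ of $\xi$ defined by $|e-e(\xi)|<1$ and by finitely many conditions $|f|=|f(\xi)|$ with $f\in F'$.

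Let $U_0\subset U$ be a small polydisc around $\xi$ with coordinates $x$. Newton's method gives tuples $\tilde x$ in $F$ that converge to $x$ uniformly on $U_0$. If $\tilde x$ is close enough to $x$, then it contains a graded basis, and it is injective and \'etale on $U_0$.

Let $\gamma$ belong to the inertia group of $K(\tilde x)$. Then $\gamma\xi\in U$, and $|x(\gamma\xi)-x(\xi)|\le|x-\tilde x|$. Therefore $\gamma\xi\in U_0$, and so $\gamma\xi=\xi$. Thus $F$ is unramified over $K(\tilde x)$.
\end{proof}

\section{Flows}

From here until the proof of Main Theorem \ref{main} we fix $D>0$, and we assume that {\em all function fields of transcendence defect smaller than $D$ are uniformizable}.

\begin{Lemma}\label{inertial}
An inertial field $F$ with $D(F)=D$ is uniformizable.
\end{Lemma}

\begin{proof}
We may assume that $F=K(x_1,\dots,x_n)$. It is enough to treat the form $dx$ and a finite set $\Sigma$ of polynomials containing the $x_i$. Set $K_i=K(x_j:j\ne i)$. For $b\in K_i$ let $\tau_\gamma$ be the substitution $x_i\mapsto x_i+\gamma b$. We look for $i$ and $b$ such that, when $\gamma$ is a Gauss variable of radius $1$:
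\begin{enumerate}
\item[(a)] $|\tau_\gamma f-f|<|f|$ for all $f\in\Sigma$;
\item[(b)] for some $f\in F$, the leading form of $\tau_\gamma f$ involves $\gamma$.
\end{enumerate}
If $\partial/\partial x_i$ is unbounded, any small $b\neq0$ will do. Otherwise take $x_i$ outside the graded basis. The distance from $x_i$ to the algebraic closure of $K_i$ is not attained, and any $b$ with $|b|$ slightly larger than this distance will do.

Such a $b$ exists unless $K_i$ is discrete. In that case $K$ is trivially valued and $K_i$ is Abhyankar by \ref{conv}, so $F$ is the function field of a surface over a trivially valued subfield. The chart is then given by embedded resolution for surfaces, followed by point blow-ups until the center lies on a single boundary component.

Assume (a) and (b). The absolute value $|f|_1=|\tau_\gamma f|$ has transcendence defect smaller than $D$. Take a chart $A$ for it that is adapted to $dx$ and to the non-zero coefficients $b^m\partial_i^{(m)}f$ of $\tau_\gamma f$, for $f\in\Sigma$. By (a), $|b^m\partial_i^{(m)}f|_1<|f|_1$ for $m>0$. So, after localizing, $A$ is adapted to $\tau_{-\gamma}f$ for all $\gamma\in K^\circ$.

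If the residue of $\gamma\in K^\circ$ is general, then $|\tau_\gamma\cdot|$ agrees with $|\cdot|_1$ on $t$ and on generators of $A$. Hence $\tau_\gamma A$ is the required chart.
\end{proof}

\begin{Lemma}\label{flow}
Let $D(F)=D$, and let $F(c)$ have a Gauss norm with radius in $|F^\times|$. Suppose that $F(c)^h\simeq F_1(c')^h$, where $D(F_1)<D$ and $F_1(c')$ is a simple transcendental valued extension of $F_1$. Then $F$ is uniformizable.
\end{Lemma}

\begin{proof}
The field $F_1$ is inertial, and a graded basis of $F_1$ is also one of $F_1(c')$. So $F_1(c')$ is inertial, and $F(c)$ is uniformizable by Lemmas \ref{hens} and \ref{inertial}.

Scale $c$ to have radius $1$. Take a chart $A$ of $F(c)$ adapted to $c$, to generators of $F$, and to a graded basis of $F$. The residue of $c$ is not a $p$-th power, so after localizing $A$ is smooth over $K(t)^\circ[c]$.

Substitution of a general $\gamma\in K^\circ$ for $c$ preserves the absolute values of $t$, and maps the smooth algebra $A/(c-\gamma)$ to $F^\circ$. The image generates $F$, so by dimension it is a connected component of that algebra. It is therefore a chart of $F$ adapted to a graded basis. Now apply \ref{facts} and Lemma \ref{inertial}.
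\end{proof}

\begin{Corollary}\label{degenerate}
A degenerate field $F$ with $D(F)=D$ is uniformizable.
\end{Corollary}

\begin{proof}
Let $x$ be a separating transcendence basis with $\partial/\partial x_1$ unbounded. If $c$ has small radius, Hensel's lemma extends $x_1\mapsto x_1+c$ to an embedding $\psi:F\to F(c)^h$ with $\psi(F)(c)^h=F(c)^h$. It preserves the leading forms of a graded basis, while the leading form of some $\psi(f)$ involves $c$. So $D(\psi(F))<D$, and Lemma \ref{flow} applies.
\end{proof}

Most of the paper is devoted to the next statement.

\begin{Proposition}\label{key}
Let $E$ be a non-degenerate uniformizable field with $D(E)=D$. Suppose that $E$ is a tame Galois extension of $E_0$, with group $G={\rm Gal}(E^h/E_0^h)$. Let $P\in E_0[w]$ be monic, and assume one of the following:
\begin{enumerate}
\item[(i)] $P=w$;
\item[(ii)] $G$ is trivial, and $P$ is separable of degree $p$ and irreducible over $E^h$.
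\end{enumerate}
Then $F=E_0[w]/(P)$ is uniformizable.
\end{Proposition}

\part{Blocks}

\section{The polydisc of a valuation}\label{secpol}

\begin{Paragraph}{\bf The set of conjugates.}
We keep the notation of Proposition \ref{key}, and write $n$ for the transcendence degree. Let $Y$ be a smooth affine model of $E_0$ on which the coefficients of $P$ are regular, and let $\xi\in Y(M)$ be the point given by $E_0\subset M$. Set
$$S=\{y\in Y(M):\ |f(y)-f(\xi)|<|f(\xi)|\ \text{ for all }\ 0\neq f\in K[Y]\}=\Gamma\xi .$$
Since $E/E_0$ is tame, Hensel's lemma makes each element of $E$ an analytic function on a neighborhood of $S$. Thus we regard the points of $S$ as embeddings of $E$. By a {\em conjugate} of $\xi$ we mean any isometric $K$-embedding of $E$. For conjugates put
$$d(y,y')=\sup_{f\in E^\times}|f(y')/f(y)-1|\le1 .$$
Write $y\sim y'$ if $d(y,y')<1$. Let $B(y)$ be the class of $y$, and $B_\rho(y)$ the closed ball of radius $\rho<1$. By the Schwarz lemma, {\em the image of an analytic map from an open polydisc to $S$ lies in one class}, and the point with coordinates $z$ is mapped at distance at most $|z|$ from the image of the origin.
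\end{Paragraph}

\begin{Paragraph}{\bf Admissible fields.}
Fix a non-principal ultrafilter on ${\mathbb N}$; all limits are taken along it. The {\em ultrapower} $L^*$ is the field of bounded sequences in $L$ modulo null sequences. Put
$$\cK=E^*,\qquad \cK_0=E_0^*,$$
with residue fields $\kappa$ and $\kappa_0$. Since $|E^\times|$ is dense, these fields are spherically complete with value group ${\mathbb R}_{>0}$. The extension $\cK/\cK_0$ is unramified with group $G$.

A complete field $\Omega$ with value group ${\mathbb R}_{>0}$ is {\em admissible} if there is a finite tuple $u$ in $\Omega^\circ$, with $p$-independent residues, such that each element of $\Omega^\circ$ has the form $\sum_{\alpha<p}u^\alpha a_\alpha^p+pa'$ with $a_\alpha,a'\in\Omega^\circ$. This property passes to completed Gauss extensions, and to ultraproducts in which the length of $u$ is fixed.

For extensions of admissible fields and of Gauss extensions, {\em the words separable and regular will refer to the residue fields}. The ultrapower of an admissible field is regular over it, and the ultrapower of a separable extension of admissible fields is separable.

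If $\Omega/\cK$ is regular and $\iota:\cK\to\Omega'$ is an embedding, the tensor product norm is multiplicative. We denote the completed fraction field by $\Omega'\otimes_\iota\Omega$, and we say that $\Omega$, or a point rational over $\Omega$, is {\em generic over $\Omega'$} in it. This operation also preserves admissibility.
\end{Paragraph}

\begin{Lemma}\label{HS}
The field $\cK$ is admissible, for a tuple $u$ of length $n$. There is a $K$-algebra homomorphism $\cK\to\cK[[z_1,\dots,z_n]]$, written $a\mapsto\sigma_z(a)=a+\cdots$, such that the coefficients of $\sigma_z(a)$ are bounded by $|a|$, and:
\begin{enumerate}
\item[(i)] $z\mapsto\sigma_z\xi$ is an isometric analytic isomorphism from the open unit polydisc onto $B(\xi)$;
\item[(ii)] if two embeddings of $\cK$ satisfy $|\iota'a-\iota a|\le\rho|a|$ for all $a$, with $\rho<1$, then $\iota'=\iota\sigma_z$ for some $z$ with $|z|\le\rho$.
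\end{enumerate}
\end{Lemma}

\begin{proof}
Consider charts of $E$ adapted to generators of $K[Y]$ and to a graded basis. If $x$ are the coordinates of such a chart, the substitution $x\mapsto x(1+c)$ defines a map $\varphi$ from the open unit polydisc to $Y$. The functions to which the chart is adapted have constant leading form along $\varphi$.

Fix a top form $\omega$. By non-degeneracy, the numbers $|\omega/\dlog x|$ have a positive infimum. Choose charts $(x^{(j)},\varphi_j)$ for which this number is within a factor $e^{\epsilon_j}$ of the infimum, with $\epsilon_j\to0$.

For any chart adapted to the generators and coordinates of the $j$-th one, $\varphi=\varphi_j\theta$, where $\theta$ is a self-map of the polydisc with Jacobian at least $e^{-\epsilon_j}$ at the origin. Such a map has an inverse on $|c|<e^{-2\epsilon_j}$. Hence {\em every} $f\in E$ is bounded by $|f|$ along $\varphi_j$ on that polydisc. For $a=(a_j)$, define $\sigma_z(a)$ as the limit of the series $a_j(\varphi_j(z))$.

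Put $u=(u^{(j)})$, where $u^{(j)}$ is $x^{(j)}$ divided by $p$-th powers chosen so that $|u^{(j)}|\to1$. Then $\sigma_z(u)$ has unimodular Jacobian, so the residues of $u$ are $p$-independent.

A chart is \'etale over a polynomial ring over $K(t)^\circ$. So, modulo $p$, each of its elements is a sum of terms $x^\alpha f^p\in E^\circ$ with $\alpha<p$. Taking the largest term for each $\alpha$, we see that modulo $p$ any finite subset of $E^\circ$ lies in a module over the $p$-th powers with $p^n$ generators. This statement passes to $\cK$, which is therefore admissible.

(i) By Hensel's lemma $B(\xi)$ lies in the image of $\varphi_j$, so $x^{(j)}$ is injective on it. The map $z\mapsto x^{(j)}(\sigma_z\xi)/x^{(j)}(\xi)$ has Jacobian at least $e^{-\epsilon_j}$. Apply the inverse function theorem and let $\epsilon_j\to0$.

(ii) Choose $z$ with $\iota\sigma_z(u)=\iota'(u)$. By admissibility, the relative distance $d$ between these two embeddings satisfies $d\le\max(d^p,|p|d)$. So $d=0$.
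\end{proof}

The map $\sigma$ extends, with the same bounds, to Gauss extensions of $\cK$, by fixing the variables and using Hensel's lemma. It then extends to their ultraproducts.

\begin{Definition}
A {\em marking} of a conjugate $y$ over $\Omega$ is a separable $K$-embedding $\iota:\cK\to\Omega$ with $\iota\xi=y$. A conjugate $y$ over an admissible field $\Omega$ is {\em tight} if its ultrapower $y^*:\cK\to\Omega^*$ is a marking.

Let $\Omega$ be separable over $L$. A conjugate $X$ over $\Omega$ is {\em algebraic over $L$} if there are a Gauss extension $L'/L$ and a point $y\in Y(L')$ such that $y\sim X$ in some completed Gauss extension of $\Omega$ that is separable over $L'$.
\end{Definition}

Tightness and algebraicity are preserved by separable extensions of admissible fields. They are also preserved when a point is replaced by an equivalent one over the same field.

\begin{Lemma}\label{thick}
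Let $\Omega$ be admissible and regular over $\cK$, and let $X\in S(\Omega)$ be tight and algebraic over $\cK$. Then $B_\rho(X)$ is the image of a closed polydisc under an algebraic map defined over a Gauss extension of $\cK$. The absolute value
$$Q(f)=\sup_{B_\rho(X)}|f|,\qquad f\in\cK[Y],$$
makes $\cK(Y)$ a regular Gauss extension of $\cK$. Its extension to $M[Y]$ by the tensor norm satisfies $\sigma_zQ=Q$ for $|z|\le\rho$.
\end{Lemma}

\begin{proof}
Let $y\sim X$ be rational over the Gauss extension $L$. We only need the lemma when $\rho\ge d(y,X)$, and we understand it with this restriction. Then $B_\rho(X)=B_\rho(y)$.

Combine $\sigma$ with the translations of the Gauss variables of $L$. The linear terms of the resulting map $\tilde\sigma$ reduce to a basis of the derivations of $\kappa_{L^*}$. Since $y$ is tight, $\tilde\sigma(y^*u)$ has a unimodular maximal Jacobian minor. By Lemma \ref{HS}, $z\mapsto\tilde\sigma_zy$ maps the polydisc of radius $\rho$ onto $B_\rho(y)$. A truncation of these series, in \'etale coordinates, has the same image.

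Thus $Q$ is Abhyankar. It is also induced by the point $X^*\sigma_z\xi$, with $z$ a Gauss variable of radius $\rho$, so it is regular. Finally, $\sigma_z$ extends to $L$ and moves $y$ by at most $|z|$.
\end{proof}

\section{Blocks}

\begin{Paragraph}\label{lattices}{\bf Canonical lattices.}
Let $V$ be a finite dimensional $K$-vector space. A {\em lattice} is the $M^\circ$-span of a basis of $V\otimes M$. The distance $\dist(\Lambda,\Lambda')$ is the least $\epsilon$ such that the two associated norms agree up to factors $e^{\pm\epsilon}$.

A lattice $\Lambda$ defined over $\cK$ is represented by a sequence of lattices $\Lambda_j$ defined over $E$. We call it {\em canonical} if $\dist(\Lambda_j,\Lambda)\to0$. In this case, for a conjugate $y=\gamma\xi$, the lattice
$$\Lambda(y):=\gamma\Lambda=\lim\Lambda_j(y)$$
depends only on $y$. Conversely, a lattice fixed by $\Aut(M/E)$ is canonical: compare its images under the two natural embeddings $\cK\to\cK^*$, which agree on $E$.

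An absolute value $Q$ on $\cK[Y]$ gives a lattice for each $V\subset K[Y]$. We call $Q$ canonical if all these lattices are, and then $Q(y)$ is defined in the same way.
\end{Paragraph}

\begin{Definition}
A {\em block} is a set $\Delta=\cX(M^\circ)$, where $\cX$ is a smooth affine $\cK^\circ$-model of $Y$ with geometrically irreducible special fiber $U$, such that $\xi\in\Delta\subset S$, and such that $\gamma\Delta=\Delta$ for every $\gamma\in\Aut(M/K)$ for which the conjugate $\gamma\xi$ lies in $\Delta$.

For any $\gamma$ we write $\Delta(\gamma\xi)=\gamma\Delta$. The group $G$ permutes the blocks, and a $G$-stable block is defined over $\cK_0$.
\end{Definition}

\begin{Lemma}\label{criterion}
Let $Q$ be a canonical absolute value that makes $\cK(Y)$ a regular Gauss extension of $\cK$. Suppose that its generic point $y$ lies in $S$ and satisfies $Q(y)=Q$. Then $Q$ is the supremum norm of a block $\Delta$.

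For any block $\Delta$, its stabilizer $\Gamma_\Delta\subset\Gamma$ acts on $U$ through a unipotent algebraic group, in which it is dense, and which acts transitively.
\end{Lemma}

\begin{proof}
Let $\cX$ be the model generated by the lattice $\Lambda$ of $Q$ in a large space $V$. Since $Q$ is Gauss, its center is a smooth generic point of a component $U$ of the special fiber.

The stabilizer of $Q$ in $\Gamma$ acts linearly on the reduction of $\Lambda$. It preserves the flag induced by any flag of $V$, and acts trivially on its quotients. So its Zariski closure is unipotent. By hypothesis, the orbit of $\bar\xi$ contains the generic points of $U$. Orbits of unipotent groups on affine varieties are closed. Hence $U$ is one orbit, $\cX$ is smooth along $U$, and $U$ is a connected component of the special fiber. After enlarging $V$ there are no other components.

Let $\Delta=\cX(M^\circ)$. By the maximum principle $\Delta\subset S$. The matrices that compare $\Lambda_j(\cdot)$ with $\Lambda$ are analytic on $\Delta$, and their norms at the generic point tend to $1$. So $\Lambda(y')=\Lambda$ for every $y'\in\Delta$.
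\end{proof}

\begin{Paragraph}\label{Psi}{\bf Thickening a block.}
By smoothness, the identity of $\cX$ lifts to a family of isomorphisms
$$\Psi(\cdot,z):\Delta\to\sigma_z\Delta,\qquad |z|<1,$$
analytic in $z$, with $\Psi(\xi,z)=\sigma_z\xi$. By the Schwarz lemma, $\Psi(\cdot,z)$ moves points by at most $|z|$.

The Jacobian of $z\mapsto u^{(j)}(\Psi(y,z))$ is at least as large at the generic point $y$ of $\Delta$ as at $y=\xi$, where it tends to $1$. Therefore {\em the generic point of a block is tight}.

By Lemmas \ref{thick} and \ref{criterion}, $B_\rho(\xi)$ is a block, and so is
$$\Delta_\rho=\bigcup_{y\in\Delta}B_\rho(y).$$
Indeed, those lemmas give a block containing $\Delta_\rho$. If $\gamma\xi$ belongs to it, then its generic point is within distance $\rho$ of both $\Delta$ and $\gamma\Delta$, and $\Psi$ shows that $\gamma\xi\in\Delta_\rho$.

Let $U_\rho$ be the special fiber of $\Delta_\rho$, and let $A_\rho$ be the image of $\kappa[U_\rho]$ in $\kappa[U]$. These algebras decrease as $\rho$ increases. The variety $\Spec A_\rho$ is a closed orbit in $U_\rho$, and is therefore smooth. Two points of $\Delta$ are equivalent if and only if they have the same image in some $\Spec A_\rho$. Define
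$$s(\Delta)=\lim_{\rho\to1}\dim A_\rho .$$
Once the dimension has stabilized, the transition maps have finite fibers, by homogeneity.
\end{Paragraph}

\begin{Paragraph}\label{disc}{\bf The disc attached to $P$.}
If $P=w$, put $r_P=1$. Otherwise, let $w_0$ be a root of $P$, and let $r_P>0$ be its distance to $E$. This distance is attained in $\cK$, and the condition $|P|\le r_P^p$ defines a disc of radius $r_P$ with center in $\cK$. The reduction $\bar P$ of $P$ on this disc has no root in $\kappa$, and $P$ is irreducible over $\cK$. So $\bar P$ is irreducible of degree $p$.

For a block $\Delta$ set
$$\Delta'=\{(y,w):\ y\in\Delta,\ |P(y,w)|\le r_P^{\deg P}\}.$$
We claim that $\Delta'$ is given by $|w-a(y)|\le r_P$ for some $a\in\cK[Y]$.

Let $L=\cK(y)$, with $y$ generic in $\Delta$, and let $w$ be generic in the disc over $y$. The residue of $P$ is transcendental, so $L(w)$ is Abhyankar. The disc has a center in $L^*$, so $L(w)/L$ is separable, and hence Gauss. Thus the disc has a center in an unramified extension of $L$, and then in $L$, by taking a trace. Translating by $\Gamma_\Delta$, we obtain centers locally on $U$, and they can be glued because $\cX$ is affine. This proves the claim.

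So $\Delta'$ has special fiber $U'=U\times\bA^1$, and on it $\bar P$ is monic in the last coordinate. The group generated by $\Gamma_\Delta$ and the translations of $w$ is unipotent and transitive on $U'$.
\end{Paragraph}

\section{Lines}

\begin{Definition}
A {\em line} in a $G$-stable block $\Delta$ is a morphism $\bA^1\to U'$ over $\kappa_0$ such that the origin is mapped over $\bar\xi$, the function $\bar P$ is constant along it, and its image in $\Spec A_\rho$ is non-constant for all $\rho$.
\end{Definition}

\begin{Proposition}\label{line}
If some $G$-stable block has a line, then $F$ is uniformizable.
\end{Proposition}

\begin{proof}
{\bf Step 1. A curve over $E_0$.} Write $E_0=K(x)(e)$, with $x$ a separating transcendence basis. Lift the line to a map over $\cK_0$ from the closed unit disc to $\Delta'$, starting over $\xi$. Approximate its coordinates closely by polynomials $x(c)$, $e(c)$, $w(c)$ with the same constant terms. Then replace their coefficients by the $j$-th terms of representing sequences in $E_0$, and correct $e(c)$ by Hensel's lemma.

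We obtain a curve $\psi(c)$ in $Y$, algebraic over $E_0(c)$, with $\psi(0)=\xi$. It is defined, with bounds independent of $j$, on a fixed disc of radius greater than $1$.

Fix $\rho$ with $\dim A_\rho=s(\Delta)$, and let $r$ be the largest radius for which $\psi$ stays in $\Delta_\rho$. The lattices of $\Delta$ and $\Delta_\rho$ are canonical. It follows that $r\to1$ with $j$, and that the functions of any fixed space $V\otimes\cK$ are bounded on $|c|\le r$ by $1+o(1)$ times their norm on $\Delta$.

So, for large $j$, this disc reduces to a non-constant curve in the closed subvariety $\Spec A_\rho$ of $U_\rho$. In particular it is not contained in $B(\xi)$. By the Schwarz lemma, no larger disc is mapped into $S$. Therefore, for a Gauss variable $c$ of radius $r'\in|E_0^\times|$ slightly larger than $r$, the embedding $\psi:E_0\to E_0(c)^h$ satisfies
$$D(\psi(E_0))<D .$$

{\bf Step 2. The flow is invertible.} The coefficients of $\psi$ are rational functions of $\xi$. So we can iterate it with $c$ fixed, and obtain points $y_0=\xi$, $y_1=\psi(c)$, $y_2,\dots$ with $y_{i+1}$ rational over $K(y_i,c)^h$.

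At radius $r$ we have $y_1\in\Delta_\rho$. Choose $\gamma\in\Gamma$ with $\gamma\xi=y_1$ and $\gamma c=c$. Then $y_i=\gamma^i\xi$, and $\gamma$ stabilizes $\Delta_\rho$. Its action on $U_\rho$ is unipotent, so it has finite order $q$. Hence $y_q\in B(\xi)$.

This is an open condition, so it still holds at radius $r'$. There, the embedding $\xi\mapsto y_q$, $c\mapsto c$ moves each element of $E_0(c)$ by a relative amount at most $d(\xi,y_q)<1$, and so it has dense image. By (\ref{dense}), $K(y_q,c)^h=E_0(c)^h$. A fortiori,
$$\psi(E_0)(c)^h=E_0(c)^h .$$
If $P=w$, we conclude by Lemma \ref{flow}.

{\bf Step 3. The extension of degree $p$.} Set
$$R(v)=P(\xi,w(0)+v),\qquad R_1(v)=P(\psi(c),w(c)+v).$$
All the Taylor coefficients of $\bar P$ in the last coordinate are constant along the line. To see this, suppose first that $r_P$ is attained in $E$. Then $\bar P$ has constant coefficients, so the last coordinate is constant on the line. Otherwise, no polynomial over $E$ of degree less than $p$ has a root in the disc, since the average of its conjugate roots would be a center. Then the Hasse derivatives of $P$ have constant leading forms on $\Delta'$.

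Consequently $|R-R_1|\le\pi r_P^p$ on $|v|\le r_P$, where $\pi<1$ is independent of $j$. Let $v_0=w_0-w(0)$. As $\bar P$ is irreducible, $1,v_0,\dots,v_0^{p-1}$ are orthogonal over $E(c)$ up to a factor $1+o(1)$.

If $\bar P$ is separable, $R_1$ has a root close to $v_0$ in $F(c)^h$. Otherwise $\bar P=v^p+g$ with $g\notin\kappa^p$. In this case, for some coordinate $x_i^{(j)}$ of Lemma \ref{HS}, the logarithmic derivative of $R(0)$ has absolute value $(1+o(1))r_P^p$. Apply $x_i^{(j)}\mapsto x_i^{(j)}(1+z)$ to the coefficients of $R_1$, keeping $c$ fixed. By Hensel's lemma, $v_0$ becomes a root for some $z\in F(c)^h$ with $|z|\le\pi+o(1)$.

In both cases we get a homomorphism $E(c)^h[v]/(R_1)\to F(c)^h$. Its relative distance to the linear bijection $v^m\mapsto v_0^m$ is less than $1$, so it is injective with dense image. By (\ref{dense}) and Step 2, $F(c)^h\simeq F_1(c)^h$, where $F_1=\psi(E)[w]/(\psi P)$. Lemma \ref{flow} applies.
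\end{proof}

\begin{Proposition}\label{gap}
Let $\Delta$ be a $G$-stable block. If $A_\rho$ is not constant for $\rho$ close to $1$, then some $\Delta_\rho$ has a line.
\end{Proposition}

\begin{proof}
We work over $\kappa_0$. Let $A'_\rho$ be the image of $\kappa_0[U'_\rho]$ in $\kappa_0[U']$. By \ref{disc} it is a polynomial ring in one variable over $A_\rho$, and it contains $\bar P$.

The transitive unipotent group of \ref{disc} preserves $A'_\rho$. It is Galois stable, so it is defined over the perfect closure of $\kappa_0$. Take a central series of its identity component. Over a finite purely inseparable extension $\kappa'$, this gives coordinates $t_1,t_2,\dots$ that identify $U'$ with an affine space. It also gives, for each $i$, a curve $g_i(a)$ in the group that fixes $t_l$ for $l<i$, adds a non-constant polynomial in $a$ to $t_i$, and adds a polynomial in $a,t_1,\dots,t_{l-1}$ to $t_l$ for $l>i$.

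Give the $t_i$ rapidly increasing positive integer weights, and refine the weight to a monomial order. Expanding $f\circ g_i(a)$ in powers of $a$, we see that the algebra of initial monomials of $A'_\rho\otimes\kappa'$ is stable under Hasse derivatives. It is therefore generated by some of the powers $t_i^{q_i}$, where each $q_i=q_i(\rho)$ is a power of $p$. Hence $A'_\rho\otimes\kappa'$ is a polynomial ring in elements $f_i$ with these initial monomials.

The set of indices that occur is eventually constant. Call an index {\em high} if $q_i(\rho)$ is unbounded, and {\em low} otherwise. By hypothesis there are high indices.

The elements of ${\rm End}_{\kappa_0}(\kappa')$ act on $\kappa'[t]=\kappa_0[U']\otimes\kappa'$ as differential operators. So they raise weights by at most a constant $C$. Fix $m$ larger than the weight of $\bar P$, and larger by $C$ than the weights of the low $f_i$. Let $J\subset A'_\rho$ be the ideal generated by the elements of weight at most $m$ that vanish at $(\bar\xi,0)$.

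For $\rho$ close to $1$, $(A'_\rho/J)\otimes\kappa'$ is the polynomial ring in the high $f_i$. Its weights are all divisible by a power of $p$ greater than $C$. So the weight filtration is stable under ${\rm End}_{\kappa_0}(\kappa')$, and it descends to $\kappa_0$.

A form of a positively graded polynomial ring is a polynomial ring. Hence $A'_\rho/J$ is a polynomial ring over $\kappa_0$, of positive dimension, in which $\bar P$ is constant. Any straight line through the image of $(\bar\xi,0)$ in its spectrum is a line in $\Delta_\rho$.
\end{proof}

\begin{Lemma}\label{normal}
Suppose that $A_\rho$ is constant for $\rho$ close to $1$. Then there are $\rho_0<1$, a coordinate sub-polydisc $B^\perp$ of the open unit polydisc, and an analytic map $\zeta:\bigcup_\rho\Delta_\rho\to B^\perp$ over $\cK$, such that for $z\in B^\perp$ and $\rho_0\le\rho<1$,
$$\Delta_\rho(\sigma_z\xi)=\{y:\ |\zeta(y)-z|\le\rho\}.$$
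\end{Lemma}

\begin{proof}
After thickening $\Delta$, there is a smooth closed subvariety $\bar Z\subset U$ through $\bar\xi$ that maps isomorphically onto $\Spec A_\rho$ for all $\rho$ close to $1$. Lift it to a smooth affinoid $Z\subset\Delta$ through $\xi$.

Distinct residue classes of $Z$ are not equivalent. The local coordinates of $Z$ extend to functions bounded by $1$ on each $\Delta_\rho$. So the residue polydisc of $Z$ at $t$ embeds isometrically in $B(t)$. Lifting the map $U\to\bar Z$, we see that $\Delta$ lies within some distance $\rho_0<1$ of $Z$. Hence $\Delta_\rho$ is the $\rho$-neighborhood of $Z$ for $\rho\ge\rho_0$.

For $t\in Z$, let $\ell_t$ be the reduction of the component of $\partial_z\Psi(t,0)$ normal to $Z$ in $B(t)$. Suppose that $\ell_t$ kills the reduction of a unit vector $e$. If $|\lambda|$ is slightly larger than $\rho_0$, then $\Psi(t,\lambda e)\in\Delta_{\rho_0}$. The blocks $\sigma_{\lambda e}\Delta_{\rho_0}$ and $\Delta_{\rho_0}$ meet, so they are equal, and therefore $\ell_\xi(\bar e)=0$.

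Choose $B^\perp$ complementary to the tangent space of $Z$ at $\xi$. We have shown that every $\ell_t$ is invertible on it. So, for each $t$, the map $\Psi$ is an isometry from the product of the residue polydisc at $t$ with $B^\perp$ onto $B(t)$. Thus $\Psi:Z\times B^\perp\to\bigcup\Delta_\rho$ is an isomorphism. Let $\zeta$ be the second component of its inverse.
\end{proof}

\part{Rigidity and elimination}

\section{Blocks without lines}\label{secrig}

In this part, $\Delta$ is a $G$-stable block {\em without lines} that satisfies Lemma \ref{normal}, with $\Delta=\Delta_{\rho_0}$. We fix $\rho_1\in(\rho_0,1)$ and put $\Delta_1=\Delta_{\rho_1}$.

\begin{Paragraph}\label{hilbert}{\bf The Hilbert point.}
Choose a finite dimensional space $V\subset K[Y][w]$, with an ordered basis beginning with $1,P$. Take it so large that the lattice $\Lambda$ of $\Delta'$ generates the model of $\Delta'$, and that the lattices in $V_0=V\cap K[Y]$ generate the models of $\Delta$ and $\Delta_1$. Let $f_1,\dots,f_l\in\Lambda$ be a basis of the lattice of $\Delta_1$ in $V_0$.

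A basis of $V\otimes M$ is {\em adapted} if it is triangular with respect to the given one, and begins with multiples of $1$ and $P$. The lattice $\Lambda$ is canonical and has an adapted basis over $\cK_0$. Let $\sN$ be the group of unipotent changes of adapted basis.

The space $V$ embeds $Y\times\bA^1$ in a projective space. Consider the ideal of its closure in a degree large enough to embed the Hilbert scheme in a Grassmannian. Fix a Pl\"ucker vector of this ideal. Its coordinates in an adapted basis form a vector $\eta$ in a representation $W$ of $\sN$. We normalize it to have norm $1$ for $\Lambda$, and write $\eta_0\in W(\kappa_0)$ for its reduction.

Let $\sB$ be the product of the group of all changes of adapted basis with the scalars acting on $W$. Fix a complete $\sB$-stable flag $W=W_0\supset W_1\supset\dots\supset0$.

Let $H_i$ be the largest split subgroup of the stabilizer of $\eta_0$ modulo $W_i$ in $\sN$, and let $H$ be the last of these groups. The formation of $H_i$ commutes with separable extensions. The map $h\mapsto h\eta_0-\eta_0$ is a character $H_i\to W_i/W_{i+1}=\bG_a$. A subgroup generated by images of affine spaces is split. So $H_{i+1}$ contains the commutators and $p$-th powers of $H_i$, and $H_i/H_{i+1}$ is a vector group (see \cite[Appendix B]{CGP}).

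On this vector group the character is an additive polynomial
$$\Phi_i(b)=\sum_\nu\bigl(c_\nu b_\nu^{q_\nu}+\text{lower terms in }b_\nu\bigr),$$
whose kernel contains no $\bG_a$. A non-trivial zero of the principal part $\sum c_\nu b_\nu^{q_\nu}$ allows a change of variables that lowers some $q_\nu$. So we may assume that {\em the principal part is anisotropic}. It remains so over separable extensions. Fix a section $s_i(b)$ of $H_i\to H_i/H_{i+1}$.
\end{Paragraph}

\begin{Lemma}\label{Hfix}
The group $H$ fixes the reductions of $f_1,\dots,f_l$.
\end{Lemma}

\begin{proof}
The group $H$ acts on $U'$ and preserves $\bar P$. It is an affine space over $\kappa_0$, and $\Delta$ has no lines. So the orbits of the points over $\bar\xi$ are contracted in $\Spec A_{\rho_1}$.

Let $y$ be the generic point of $\Delta$. It is tight and $\Lambda(y)=\Lambda$. Over the ultrapower of $\cK(y)$, both $H$ and $y^*H$ are the largest split subgroup of the same stabilizer, so they coincide. By conjugation, the orbits of the points over $\bar y$ are contracted too.
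\end{proof}

\begin{Paragraph}\label{constants}{\bf Constants.}
Let $\kappa_1\subset\kappa$ be a finitely generated field over which all these data are defined, and let $\beta$ be the generic element of $\sB$. Fix $i$, and let $k_0\subset\kappa(\beta)$ be generated by the coordinates of $\beta\eta_0$ modulo $W_i$.

A {\em $\lambda$-step} enlarges a subfield of $\kappa(\beta)$ by adjoining the elements $b_\nu$ of a relation $a_0=\sum a_\nu b_\nu^p$, where $a_0,a_1,\dots$ lie in the subfield and $a_1,a_2,\dots$ are linearly independent over $\kappa(\beta)^p$. The field $\kappa(\beta)$ is separable over the closure $k_\infty$ of $k_0$ under these steps. Hence finitely many steps give a field $k_1$ over which $k_2=k_1\kappa_1(\beta)$ is separable and linearly disjoint from $k_\infty$.

Choose a finitely generated field $\kappa_2\subset\kappa$ with $k_2\subset\kappa_2(\beta)$ for all $i$, and lift it to $\cK^\circ/p$.

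Below, $C$ denotes constants that depend only on these choices. We write $a\approx a'$ if $|a-a'|\le\pi$, where $\pi\in[|p|,1)$ also depends only on them. Both may be increased a bounded number of times. Thus $\eta(\Lambda)\approx\eta_0$, and the coordinates of the $f_\nu$ are $\approx$ $H$-invariant vectors.

We finally choose $\delta_0>0$ so small that $\pi e^{C\delta_0}<1$. All quantities below have norm at most $e^{C\delta_0}$. So the finitely many polynomial identities over $\kappa_2$ that we use hold for them up to $\approx$. In particular, for a homomorphism $\iota:\kappa_1\to\Omega^\circ/\pi$, we may speak of elements of $\iota H_i$: they are the values of a fixed parametrization of $H_i$, with lifted coefficients.
\end{Paragraph}

\begin{Lemma}\label{rigid}
Suppose that the principal parts of all the $\iota\Phi_l$ are anisotropic over $\kappa_\Omega$. Let $g\in\sN(\Omega)$ have norm at most $e^{C\delta_0}$, and suppose that $g\cdot\iota\eta_0$ has norm at most $e^\epsilon$ modulo $W_i$. Then $g=g'h$, with $h\in\iota H_i$ and $\|g'\|\le e^{C\epsilon}$.
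\end{Lemma}

\begin{proof}
Suppose that $g=g'h$ with $h\in\iota H_l$ and $l<i$. Write $h\approx s_l(b)h'$ with $h'\in\iota H_{l+1}$. Then $|\Phi_l(b)|\le e^{C\epsilon}$, so $|b|\le e^{C\epsilon}$ by anisotropy. Absorb $s_l(b)$ into $g'$ and continue.
\end{proof}

Let $\xi'$ be a conjugate with a marking $\iota$ over $\Omega$. A {\em tilt} of $\Lambda(\xi')$ is a lattice obtained from it by a change of basis in $\iota H$ of norm at most $e^{C\delta_0}$. Its Hilbert point reduces to $\iota\eta_0$. By Lemma \ref{Hfix} it contains the $\iota f_\nu$, and their coordinates have the same reductions as before.

\begin{Corollary}\label{tilt}
Let $\Lambda'$ have an adapted basis over $\Omega$, with $\dist(\Lambda',\Lambda(\xi'))\le\delta_0$. Suppose that the absolute values of its diagonal entries, and the norm of $\eta(\Lambda')$, agree with those for $\Lambda$ up to factors $e^{\pm\epsilon}$. Then $\Lambda'$ is within distance $C\epsilon$ of a tilt of $\Lambda(\xi')$. \qed
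\end{Corollary}

\section{Elimination of the marking}

A marking involves transcendental constants over which we have no control. We now show that, up to a tilt, they can be eliminated.

Let $K_0$ be either $\cK$, or an algebraically closed non-trivially valued extension of $K$ whose value group contains the absolute values used to normalize $\Lambda$ and $\eta$. Let $\cO$ be a local ring of a smooth $K_0^\circ$-scheme at a point of its special fiber. Its fraction field $L$ is a Gauss extension of $K_0$. A {\em test point} is a $K_0^\circ$-homomorphism $\cO\to\Omega^\circ$ such that $\kappa_\Omega$ is separable over the residue field at its center. It is {\em generic} or {\em closed} according as this center is the generic or the closed point of the special fiber.

\begin{Lemma}\label{additive}
Let $\Omega$ be a generic test point. Let $\Phi$ be a polynomial over $\cO$ of the same shape as $\Phi_i$, whose principal part $\Phi^+$ is anisotropic over the residue field of $\cO$ and over $\kappa_\Omega$. Let $a\in\cO\otimes K_0$. Suppose that $|\Phi(b)+a|\le1$ for a tuple $b$ in $\Omega$ with $|b|\le e^{C\delta_0}$. Then there is a tuple $b'$ in $\cO\otimes K_0$ with $|b-b'|\le1$.
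\end{Lemma}

\begin{proof}
Let $q=\max q_\nu$. The map $\Phi^+:\bigoplus\cO/p^{1/q_\nu}\to\cO/p$ is linear over the $q$-th powers, and both sides are finite free modules over them. It is injective modulo the maximal ideal of the ring of $q$-th powers: the terms of lowest order in a relation would give a zero of $\Phi^+$ over the residue field. So $\Phi^+$ has a linear retraction $T$. By scaling with $q$-th powers of constants, we extend $T$ to elements of norm at most $e^{C\delta_0}$, with values defined up to $\approx$.

The map $T$ gives best approximations. Precisely, if $f\in\cO\otimes K_0$ and $|f-\Phi^+(b)|\le\theta$ with $\theta\ge1$, then $|f-\Phi^+(Tf)|\le\theta$. Otherwise, the leading coefficient of $f-\Phi^+(Tf)$ would be a non-zero element of $\kappa_L$ that is killed by $T$ and lies in the image of $\Phi^+$ over $\kappa_\Omega$. But $\Phi^+$ is injective over $\kappa_\Omega\otimes_{\kappa_L}\kappa_\Omega$, by separability. So this element would lie in the image over $\kappa_L$, which is impossible.

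Write $\Phi=\Phi^++\Phi^-$, and define
$$b^{(0)}=0,\qquad b^{(m+1)}=T\bigl(-a-\Phi^-(b^{(m)})\bigr).$$
Let $\theta_m=\max_\nu(1,|b_\nu-b_\nu^{(m)}|^{q_\nu})$. By anisotropy and the previous paragraph, $\theta_{m+1}\le\theta_m^{1/p}$.

All the data are defined over a finitely generated smooth subalgebra of $\cO$; measure degrees in its generators. Modulo $p$, a polynomial of degree $d$ is a combination of finitely many fixed elements, whose coefficients are $q$-th powers of polynomials of degree at most $d/q$. Therefore the $\nu$-th component of $T$ sends degree $d$ to degree at most $d/q_\nu+O(1)$. So $d_m=\max q_\nu\deg b_\nu^{(m)}$ satisfies $d_{m+1}\le d_m/p+O(1)$, and the $b^{(m)}$ lie in a finite dimensional $K_0$-space.

In that space they are the centers of nested balls. If $K_0=\cK$, these balls have a common point $b'$. If $K_0$ is algebraically closed, they have a common point over its spherical completion. The conditions $|\Phi(b')+a|\le1$ and $|b'|\le e^{C\delta_0}$ involve finitely many coefficients, so by model completeness they have a solution over $K_0$. By anisotropy, $|b-b'|\le1$.
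\end{proof}

\begin{Proposition}\label{elim}
Suppose given a generic and a closed test point of $\cO$, each with a marked conjugate $\xi'$. Suppose also given an adapted basis over $\cO\otimes K_0$ whose lattice at each test point is within distance $\delta_0$ of $\Lambda(\xi')$.

Then, after replacing $\cO$ by a local essentially smooth extension, and the test fields by completed Gauss extensions, there is an adapted basis over $\cO\otimes K_0$ whose lattice at each test point is a tilt of $\Lambda(\xi')$.
\end{Proposition}

If only a generic test point is given, we apply this with $\cO=L^\circ$, taking that point twice.

\begin{proof}
Scale the diagonal entries so that they have the absolute values of those of $\Lambda$. By Corollary \ref{tilt}, it suffices to make $\eta$ integral by a change of basis of norm at most $e^{C\delta_0}$. Assume that $\eta$ is integral modulo $W_i$.

{\bf Step 1. Moving the constants into $\cO$.} By Lemma \ref{rigid}, at each test point $\eta\approx h\cdot\iota\eta_0$ modulo $W_i$, with $h\in\sB(\Omega^\circ)$. Enlarge $\cO$ and change the basis by a generic element of $\sB$. Then $(\iota,h)$ defines a separable embedding $\kappa(\beta)\to\kappa_\Omega$, and a homomorphism $\kappa_2(\beta)\to\Omega^\circ/p$.

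Say that an element of $\kappa_2(\beta)$ is {\em represented} if its images at the two test points are $\approx$ those of a single element of $\cO$. The represented elements form a field, since a representative of a non-zero element is a unit at the closed test point. This field contains $k_0$.

Consider a $\lambda$-step $a_0=\sum a_\nu b_\nu^p$ in which the $a$'s are represented. The representatives of $a_1,a_2,\dots$ are independent over the $p$-th powers at the closed point. So they extend to a basis of $\cO/p$ over its $p$-th powers. By separability, this basis remains independent at the generic test point. Expand the representative of $a_0$ in it and compare coefficients, first at the generic and then at the closed test point. We find that the $b_\nu$ are represented, with $\pi$ replaced by $\pi^{1/p}$.

We obtain a homomorphism $k_1\to\cO/\pi$. Replace $\cO$ by a lift of a localization of the essentially smooth algebra $(\cO/\pi)\otimes_{k_1}k_2$, and extend the test points generically. We now have $\iota':\kappa_1\to\cO/\pi$, and after a change of basis in $\sB(\cO)$,
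$$\eta\approx\iota'\eta_0\pmod{W_i}.$$
The principal parts remain anisotropic under $\iota'$ at both test points. Indeed, by linear disjointness, the new residue fields embed in those of $\kappa_\Omega\otimes_{k_\infty}\kappa(\beta)$ at its generic points, and these are separable over the second factor.

{\bf Step 2. The next coordinate.} Write $\eta\approx\iota'\eta_0+a$ modulo $W_{i+1}$, where $a\in\cO\otimes K_0$ is the coordinate in $W_i/W_{i+1}$. At the generic test point, $g\eta$ is integral for some $g\in\sN(\Omega)$ of norm at most $e^{C\delta_0}$. By Lemma \ref{rigid}, applied to $\iota'$, we may take $g\in\iota'H_i$. Hence $|\iota'\Phi_i(b)+a|\le1$ for some $b$ in $\Omega$.

Lemma \ref{additive} gives $b'$ in $\cO\otimes K_0$. The change of basis $s_i(b')$ makes $\eta$ integral modulo $W_{i+1}$.
\end{proof}

\begin{Corollary}\label{alg}
In the situation of Proposition \ref{elim}, let $\xi'$ be the conjugate at the generic test point $\Omega$, and let $X$ be a point of $\Delta(\xi')$ that is generic over $\Omega$. Then $X$ is algebraic over $L$.

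More precisely, there is a smooth affinoid $\cV$ over $K_0$, with a map to $Y$, whose generic point is mapped to a point $y\sim X$ with $y\in\Delta_1(\xi')$. The image of $\cV$ also meets the class of the conjugate at the closed test point.
\end{Corollary}

\begin{proof}
Use the final basis to close up $Y\times\bA^1$ in projective space over $\cO$. The Hilbert point is integral and primitive, so the family is flat. At each test point its affine part reduces to $\iota U'$. Let $\cV$ be given by a smooth neighborhood of these fibers.

Choose a generic point of $\Delta'(\xi')$ over $X$, and lift its reduction to a point of $\cV$. This point is generic over $L$, and it generates a Gauss extension over which the enlarged test field is separable. Its image $y$ and $X$ give the same residues to the $\iota f_\nu$. So they lie in the same residue polydisc of $\Delta_1(\xi')$, and $y\sim X$. The same argument at the closed test point gives the last assertion.
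\end{proof}

\part{Main Theorem}

\section{Generation of blocks}\label{secgen}

\begin{Definition}
Let $\Omega$ be a regular admissible extension of $\cK$, obtained by completed Gauss extensions and ultraproducts. A tight point $X\in S(\Omega)$ is a {\em step} if:
\begin{enumerate}
\item[(S1)] whenever $L$ is a Gauss extension of $\cK$, $\Omega'$ is admissible and separable over $L$, and $\iota$ is a marking over $\Omega'$ with $\iota\xi\in S(L)$, the point $\iota X$ over $\Omega'\otimes_\iota\Omega$ is algebraic over $L$;
\item[(S2)] $X$ is equivalent to the image of the generic point of a connected $\cK$-affinoid with smooth reduction, under a map into $S$ whose image meets $B(\xi)$.
\end{enumerate}
\end{Definition}

\begin{Proposition}\label{generate}
Given finitely many steps, for $\rho$ close to $1$ there is a smallest block that contains them and contains $B_\rho(\xi)$.
\end{Proposition}

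\begin{proof}
{\bf Words.} A {\em word} is a finite sequence of the given steps. The {\em end} of the empty word is $\xi$. If $\bv$ has end $T$ over $\Omega_\bv$, and $X$ is a step over $\Omega$, then the end of $X\bv$ is the point $X^*T$ over $\Omega^*\otimes_{X^*}\Omega_\bv$. Ends are tight points of $S$ over regular extensions of $\cK$.

Ends are also algebraic over $\cK$. To see this, let $\iota$ be a marking such that $\iota\xi\in S$ is algebraic, say $\iota\xi\sim y\in S(L)$. Then $y=\iota\sigma_z\xi$, and (S1) applies to the marking $\iota\sigma_z$. The map $\sigma_z$ extends to the field of $X$, and moves $X$ by at most $|z|$. So $\iota X$ is algebraic. Continue along the word with the marking $\iota X^*$.

{\bf A word of maximal dimension.} Let $e(\bv)$ be the least integer $e$ such that, for some algebraically closed $N\supset\cK$ over which the end $T$ is generic, $B(T)$ meets an $N$-subvariety of $Y$ of dimension $e$. Choose $\bv$ with $e(\bv)$ maximal. Let $Q$ be attached to its end $T$, and to $\rho$ close to $1$, by Lemma \ref{thick}.

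Let $X$ be one of the steps and $T'=X^*T$. Take $N$ for the word $X\bv$. The large balls around $T'$ are images of polydiscs under algebraic maps over an Abhyankar extension of $N$. So, by model completeness, there is $y\sim T'$ such that $N(y)/N$ is Abhyankar, of transcendence degree at most $e(\bv)$.

Let $N_1$ be an algebraically closed field containing $N$ and $\Omega^*$. We place $T'$ generically over $N_1$, as the end of the conjugate of $\bv$ by $X^*$. Then a transcendence basis of $\kappa_{N(y)}/\kappa_N$ remains algebraically independent over $\kappa_{N_1}$. Otherwise, consider the residue polydisc of $y$ on a smooth model of $N(y)$. It consists of conjugates of $y$ over $N$, so it lies in $B(T')$. It would meet an $N_1$-subvariety of dimension less than $e(\bv)$, which is impossible.

So $y$ is generic over $N_1$. For $\rho\ge d(y,T')$ and $f\in N_1[Y]$ we have
$$(X^*Q)(f)=\sup_{B_\rho(y)}|f| .$$
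The right side is determined by the valued field $N(y)$, and $N_1$ is arbitrary. Therefore {\em $X^*Q$ is invariant under $\Aut(M/N)$}.

{\bf Invariance under the steps.} Let $\Lambda=(\Lambda_j)$ now be the lattice of $Q$ in some space, and let $\Lambda'=X^*\Lambda$. By invariance, we may enlarge $N$ so that $\Lambda'$ is defined over $N$, keeping $X$ generic over $N$. Then
\begin{equation}\label{conv2}
\dist(\Lambda_j(y),\Lambda')\to0
\end{equation}
holds for $y=X$.

Property (\ref{conv2}) passes from $y$ to any $y'\in B_\rho(y)$. Indeed, $y'^*=y^*\sigma_z$ with $|z|\le\rho$, and $\sigma_z\Lambda=\Lambda$. By the maximum principle, it also passes from the generic point of the affinoid in (S2) to all the points of its geometric component. For $\rho$ close to $1$, it therefore holds for $y=\xi$.

So the sequence $(\Lambda_j)$ is Cauchy along the ultrafilter, $\Lambda$ is canonical, and $\Lambda=\Lambda'$. Thus $Q$ is canonical, and $Q(X)=Q$ for every step $X$. By conjugation, $Q(y)=Q$ for every $y$ within distance $\rho$ of the end of a word.

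By Lemma \ref{criterion}, $Q$ defines a block, which contains the steps and $B_\rho(\xi)$. Any other block with this property contains the generic point of $Q$, and hence contains this block.
\end{proof}

\section{Proof of Proposition \ref{key}}

By Proposition \ref{line}, it suffices to reach a contradiction under the assumption that no $G$-stable block has a line.

\begin{Paragraph}\label{choices}{\bf Choice of a block and of a chart.}
The balls $B_\rho(\xi)$ are $G$-stable blocks. Choose a $G$-stable block $\Delta$ with $s(\Delta)$ maximal. By Proposition \ref{gap} and Lemma \ref{normal}, after thickening it we are in the situation of Section \ref{secrig}.

For a conjugate $\xi'$, let $\Delta^\delta(\xi')$ be the set of points at which the lattice of $\Delta(\xi')$ in $V_0$ is bounded by $e^\delta$. Define $\Delta_1^\delta(\xi')$ in the same way. We make four choices, in this order.

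\begin{enumerate}
\item[1.] An adapted lattice $\Lambda_0$ over $E$, close to $\Lambda$, and $\delta>0$ such that $\dist(\Lambda_0(y),\Lambda)\le\delta_0/4$ for all $y\in\Delta^\delta(\xi)$. We also require that a fixed graded basis have constant leading forms on $\Delta^\delta(\xi)$.

\item[2.] A number $\epsilon'>0$ and a polynomial approximation $\zeta'$ of $\zeta$ on $\Delta_1$, such that each $y\in\Delta_1^{\epsilon'}(\xi)$ lies in $\Delta^\delta(\sigma_{\zeta'(y)}\xi)$. These exist by Lemma \ref{normal} and compactness. We refer to this operation, and to its conjugates, as {\em recentering}.

\item[3.] An adapted lattice $\Lambda_1$ over $E$ with $\dist(\Lambda_1,\Lambda)\le\epsilon$, and $a\in E$ such that $\Lambda_1$ is bounded by $e^\epsilon$ at $(\xi,a)$. Here $\epsilon$ is very small compared with $\epsilon'$ and $\delta_0$.

\item[4.] A chart of $E$, with coordinates $x$, adapted to generators of $K[Y]$, to the graded basis, and to the finitely many elements of $E$ that occur above. These are the entries of the matrices that compare $\Lambda_0$ and $\Lambda_1$, the diagonal entries of $\Lambda_1$, the coordinates of $\eta(\Lambda_1)$, and the values of the basis of $\Lambda_1$ at $(\xi,a)$.
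\end{enumerate}

Let $x_c$ be the point of the chart with coordinates $x(1+c)$. We take for $c$ a tuple of Gauss variables of radius $r$, and write $L_r$ for the completion of $\cK(c)$. All the elements listed in 4 have the same absolute value at $x_c$ as at $\xi$.

Say that a marked conjugate $\xi'$ is {\em near} $x_c$ if $x_c\in\Delta^\delta(\xi')$, compatibly with the analytic continuation of the elements of $E$. In this case Corollary \ref{tilt} applies to $\Lambda_1(x_c)$. A tilt contains the $\iota f_\nu$, so we obtain
\begin{equation}\label{improve}
\dist(\Lambda_1(x_c),\Lambda(\xi'))\le\delta_0/2\qquad\text{and}\qquad x_c\in\Delta_1^{\epsilon'/2}(\xi').
\end{equation}

Call $r<1$ {\em good} if some point $\sigma_z\xi\in B(\xi)$, with $z$ in $L_r$, is near $x_c$. Small radii are good. From now on $r$ is the supremum of the good radii.

Take good radii $r_i\to r$, and let $\Omega$ be the ultraproduct of the fields $L_{r_i}$. It is separable over $L_r$, and the limit of the markings $\sigma_{z_i}$ is a marking. So there is a marked conjugate $\xi'$ over $\Omega$ that is near $x_c$.
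\end{Paragraph}

\begin{Paragraph}{\bf The case $r<1$.}
At the points $\sigma_{z_i}\xi$, the graded basis differs from its value at $\xi$ by a relative amount bounded away from $1$. The leading form of any $f\in E$ is algebraic over those of the graded basis, so the same holds for $f$. Hence $\xi'\in S$. Let $X$ be a generic point of $\Delta(\xi')$ over $\Omega$. It is tight by \ref{Psi}.

\medskip
{\bf Step 1. $X$ is a step.} For (S1), the lattice $\Lambda_1(\iota x_c)$ is defined over the henselization of $L(c)$, and it is within distance $\delta_0$ of $\Lambda(\iota\xi')$. So Corollary \ref{alg} applies.

For (S2), apply Corollary \ref{alg} to the local ring of an \'etale neighborhood of the origin in the polydisc of radius $r$. The generic test point is $(\Omega,\xi')$, and the closed one is $c=0$ with the conjugate $\xi$. The affinoid $\cV$ is mapped into $S$, by the maximum principle.

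In the same way, the generic point of $\Delta$ is a step, and so are the $G$-conjugates of $X$.

\medskip
{\bf Step 2. $\xi'$ is equivalent to a point of $\Delta$.} By Proposition \ref{generate}, there is a $G$-stable block $\tilde\Delta$ that contains $\Delta$ and $X$. Let $\tilde A_\rho$ be its algebras, as in \ref{Psi}. The image of $U$ in $\Spec\tilde A_\rho$ is closed, because it is an orbit.

Two points of $\Delta$ with the same image are equivalent, so they have the same image in $\Spec A_{\rho_1}$. Hence the image of $U$ has dimension at least $s(\Delta)$. By maximality it is all of $\Spec\tilde A_\rho$, for $\rho$ close to $1$. So every point of $\tilde\Delta$ is equivalent to a point of $\Delta$. Thus $X$, and with it $\Delta(\xi')$, lies in some $\Delta_\rho$.

\medskip
{\bf Step 3. Descent to $\cK(c)$.} Corollary \ref{alg} gives a point $y\in\Delta_1(\xi')$ over a Gauss extension $L'$ of $\cK(c)$. By Step 2, $\zeta(y)$ is defined, and $\Delta_1(\xi')=\Delta_1(\sigma_{\zeta(y)}\xi)$. By (\ref{improve}) and recentering, there is $z\in B^\perp$, over the completion of $L'$, such that $\sigma_z\xi$ is near $x_c$.

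Let $z_1,z_2$ be the two images of $z$ at a generic point of the special fiber of $L'^\circ\otimes_{\cK(c)^\circ}L'^\circ$. Both points $\sigma_{z_i}\xi$ are marked and near $x_c$. By Corollary \ref{tilt} with $\epsilon=0$, the lattice of one is a tilt of the lattice of the other. So $\sigma_{z_2}\xi\in\Delta_1(\sigma_{z_1}\xi)$, that is, $|z_1-z_2|\le\rho_1$.

By faithfully flat descent, $z$ is within distance $\rho_1$ of a tuple $z'$ of rational functions in $\cK(c)$. By (\ref{improve}),
$$x_c\in\Delta_1^{\epsilon'/2}(\sigma_{z'}\xi).$$
By continuity, $|z'|<1$ and $x_c\in\Delta_1^{\epsilon'}(\sigma_{z'}\xi)$ at all radii close to $r$. After recentering, we see that these radii are good. This contradicts the definition of $r$.
\end{Paragraph}

\begin{Paragraph}{\bf The case $r=1$.}
Now the leading forms of the coordinates $x(1+c)$ are algebraically independent. So the field $K(x_c)$ generated by the image of $E$ is Abhyankar over $K$.

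Adjoin to $K$ independent variables with monomial norm, whose radii are the $|x_i|$ and the absolute values used to normalize $\Lambda$ and $\eta$. Let $K_0$ be the algebraic closure of the resulting field. Replace $\Omega$ by its compositum with $K_0$, for the tensor norm over $K$. The conjugate $\xi'$ is still marked.

The field $L=K_0(x_c)$ is a Gauss extension of $K_0$. The field $\Omega$ is separable over it, because the bounded derivations $\partial/\partial c_i$ extend $K_0$-linearly to $\Omega$.

Apply Corollary \ref{alg} to the lattice $\Lambda_1(x_c)$. It gives a conjugate of $\xi$ that is rational, as a point of $Y$, over a Gauss extension of $L$. Thus $E_0$ embeds isometrically in an Abhyankar extension of $K$, so $D(E_0)=0$. This contradiction proves Proposition \ref{key}. \qed
\end{Paragraph}

\section{Elimination of the defect}

\begin{Theorem}[{\bf Main Theorem}]\label{main}
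Every function field over $K$ is uniformizable. In particular, it is an unramified extension of a rational function field over $K$.
\end{Theorem}

\begin{proof}
We use induction on $D=D(F)$. The case $D=0$ is in \ref{facts}. By Corollary \ref{degenerate}, we may assume that $F$ is non-degenerate. By Lemmas \ref{hens} and \ref{inertial}, the assertion depends only on $F^h$.

Choose a separating transcendence basis $x$ that contains a graded basis. Every finite tame extension of $K(x)^h$ lies in a tame Galois extension $T$ that is unramified over a field obtained by adjoining roots, of order prime to $p$, of some of the $x_i$. Such a field $T$ is the henselization of an inertial field, hence of a uniformizable one.

Choose $T$ to contain the maximal tame subextension of the Galois closure of $F^h/K(x)^h$. Then $FT/T$ is a subextension of a Galois $p$-extension, so it is a tower of separable extensions of degree $p$. By Proposition \ref{key} (ii), applied at each stage, $FT$ is the henselization of a uniformizable field. Finally $FT/F^h$ is a tame Galois extension, and Proposition \ref{key} (i) gives the result for $F$.
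\end{proof}

\part{Epilogue: higher rank and polystable coverings}

\section{Proof of Theorems A and B}

The passage to higher rank is a variant of the reduction of Novacoski and Spivakovsky \cite{NS}.

\begin{Paragraph}\label{proofB}{\bf Proof of Theorem B.}
We prove in addition that finitely many given top forms can be written as a unit times a monomial times $\dlog x$. We treat trivially valued ground fields first, by induction on the rank; the case $R=F$ is clear.

In all other cases $R$ lies in the ring $F^\circ$ of a non-trivial real absolute value extending that of $K$. It is the preimage of a valuation ring $\bar R$ of $\kappa_F$, which contains $k=\kappa_K$. By Theorem \ref{main}, there is a chart $A$ of $F^\circ$ adapted to our data. Let $\mathfrak p$ be its center, and let $y$ be parameters of the special fiber at $\mathfrak p$. We apply the theorem over $k$ twice, to the restriction of $\bar R$ to the fraction field of $A/\mathfrak p$.

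The first application gives a regular local ring $\bar A_0$. Choose $h$ such that $\bar A_0[1/h]$ is a localization of $A/\mathfrak p$.

The second gives an algebra $\bar A\subset\bar R$, \'etale over $k[\bar x']$, whose local ring at the center dominates $\bar A_0$. We require it to monomialize $h$, a generator of the top forms of $\bar A_0$, and the reductions of the units and forms given by our data. Forms are reduced by dividing by $\dlog t\wedge dy$.

Let $\bar m$ be the product of the coordinates $\bar x'$. The local ring of $\bar A$, with $\bar m$ inverted, is essentially \'etale and birational over the factorial ring $\bar A_0[1/h]$. So it is a localization of that ring. Lift $\bar x'$ to $x'$ and $\bar m$ to $m$. After localizing $A$ and $\bar A$, the ring $A$ is \'etale over $C=K(t)^\circ[x'^{\pm1},y]$, and its quotient by $y$ and the maximal ideal of $K(t)^\circ$ is $\bar A[1/\bar m]$. Therefore
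$$A\times_{\bar A[1/\bar m]}\bar A\ \subset R\qquad\text{is \'etale over}\qquad C\times_{k[\bar x'^{\pm1}]}k[\bar x']$$
by patching \cite{St}.

The second ring is a filtered union of localizations of algebras generated by $x'$, by $y/m^N$, and by finitely many elements $\lambda t^\alpha/m^N$ with $|\lambda t^\alpha|<1$. If $K$ is trivially valued, Perron's algorithm \cite{Z} allows us to take these algebras to be polynomial rings. The \'etale algebra and our finitely many identities descend to one of them. \qed
\end{Paragraph}

\begin{Paragraph}{\bf Proof of Theorem A.}
By quasi-compactness, it suffices to find a suitable neighborhood of each point of the associated adic space. Locally, a smooth rigid space is open in the analytification of a smooth variety. A point is then given by a subvariety $Z$, and by a valuation ring $R$ of $F=K(Z)$ as in Theorem B.

Let $Z_0\subset Z$ be a smooth affine open set with a nowhere vanishing top form. Apply \ref{proofB} to this form, to the coordinate functions of $Z_0$ or their inverses, and to the fractions that define a given rational neighborhood of the point.

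The generators of the monomial algebra, other than $x'$, have absolute value less than $1$. So its domain contains a product of annuli that contains our point: take $1-\epsilon\le|x'_i|\le1$, and thin annuli around $|t_i|$ and $|y_i|$, with radii in $|K^\times|$.

The pull-back of the \'etale algebra to the standard model of this product is a formal scheme of the required form. Its generic fiber $U$ is open in the analytification of $Z_0$, because a birational \'etale morphism is an open immersion. By the tubular neighborhood theorem \cite{Ki}, the product of $U$ with a small closed polydisc is a neighborhood of the point in the ambient space. \qed
\end{Paragraph}

\begin{Paragraph}{\bf What remains open.}
Our results are local on the space of valuations, and the construction is not algorithmic. We do not know how to glue the finitely many charts into one proper model. So we do not obtain global resolution of singularities or global polystable reduction. Nor do we obtain a sequence of permissible blow-ups that resolves the monomial case of \cite{BV}.
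\end{Paragraph}

\end{document}
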